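# A short proof of Peluse's bound for sets with no polynomial progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Peluse's theorem that a subset of $\{1,\dots,N\}$ with no nontrivial progression $x,x+P_1(y),\dots,x+P_m(y)$ has size $O(N/(\log\log N)^c)$ when the $P_i$ have distinct degrees and zero constant terms. The proof uses no concatenation theorem, and the only result it quotes is Weyl's inequality. It also gives the same bound for all linearly independent polynomials with zero constant terms.

## 1. Introduction

Let $P_1,\dots,P_m\in\mathbb Z[y]$ have zero constant terms. Suppose that $A\subset[N]=\{1,\dots,N\}$ contains no progression
$$x,\ x+P_1(y),\ \dots,\ x+P_m(y)\tag{1}$$
with $y\ne0$. Bergelson and Leibman [3] proved that $|A|=o(N)$. Peluse and Prendiville [12] obtained a quantitative bound for $x,x+y,x+y^2$. Peluse [11] then proved that
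$$|A|\ll N/(\log\log N)^{c}\tag{2}$$
whenever the $P_i$ have distinct degrees. The best bound known for this class is $N/(\log N)^c$, due to Shao and Wang [14], who build on Peluse's inverse theorem.

Peluse's proof has three long parts:

- a PET induction that tracks the coefficients of the polynomials it produces;
- a concatenation theorem, which converts the resulting average of box norms into one global Gowers norm;
- a degree-lowering argument intertwined with a sequence of major arc lemmas.

Kuca [9] found a simpler approach to concatenation in finite groups. Kravitz, Kuca and Leng [8] proved a general version over the integers, which later work such as [4, 7] uses. To my knowledge, every existing proof of (2) for distinct degrees relies on concatenation.

We prove the following.

**Theorem 1.** *Let $P_1,\dots,P_m\in\mathbb Z[y]$ be linearly independent polynomials of degree at most $d$ with zero constant terms. If $N\ge3$ and $A\subset[N]$ contains no progression (1) with distinct terms, then*
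$$|A|\ll_{P_1,\dots,P_m}\frac{N}{(\log\log N)^{c}},$$
*where $c>0$ depends only on $d$.*

Nonzero polynomials of distinct degrees are linearly independent, and a progression with distinct terms has $y\neq0$. So Theorem 1 contains [11, Theorem 1.1].

**What is new.** The main contribution is the simpler proof. It needs no concatenation, no tracking of the form of the coefficients in PET, and no analysis of how frequencies depend on differencing parameters. Major arcs appear once, for two-term progressions.

The extension to linearly independent polynomials also appears to be new. For example, $x,\ x+y^2,\ x+2y^2+y$ is not covered by the integer results of [1, 4, 11, 13, 14]. We do not recover the stronger bound of [14] for distinct degrees, or the single-scale inverse theorem of [11].

**The idea.** When $y$ ranges over $[M]$, a crude PET argument controls the number of progressions by a Gowers-type norm on intervals shorter than $M$. Degree lowering needs such information about a dual function on intervals of length $M^d$, the diameter of the progression. Concatenation is the tool that bridges this gap.

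However, a progression-free set has an anomalous count at *every* scale $M$. Form dual functions at many widely separated scales. They all correlate with one fixed function, so two of them correlate with each other. This correlation is a count of progressions at the larger scale, in which the dual function from the smaller scale is one of the inputs. Crude PET at the larger scale then gives the information we need.

**Credit.** With this observation we can follow Peluse's finite field argument [10]. From it we take the twisted averages, the double induction and the interchange in Lemma 2(a). Inserting a dual function into the count by Cauchy–Schwarz comes from [11, 12]. Our use of two scales is a finitary substitute for the weak limits of dual functions used by Frantzikinakis [5]. PET induction is due to Bergelson [2] and Bergelson–Leibman [3], and Tao and Ziegler [16] used it with short shifts and local norms. Proposition 4 is a quantitative analogue of a theorem of Frantzikinakis and Kra [6]. The final density increment follows [11, 12].

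## 2. Notation and local norms

Fix $d\ge1$. All polynomials have degree at most $d$. A polynomial has *height at most $B$* if its coefficients are integers of modulus at most $B$. Throughout,
$$0<\delta\le 1/2,\qquad B\ge1/\delta,$$
so constant factors can be absorbed into $\delta^{O(1)}$ and $B^{O(1)}$. Unless indicated otherwise, implied constants depend only on $d$ and on the integers $k,m,s$ below. The letters $q,q',H,L,M$ denote positive integers. We write $e(t)=e^{2\pi it}$, and $\|t\|_{\mathbb T}$ for the distance from $t$ to $\mathbb Z$.

We often use the *shift rule*: replacing $y$ by $y+h$ in the average of a 1-bounded function over $y\in[M]$ changes the average by at most $2|h|/M$.

We quote one classical result; see [15, Lemma 1.1.16].

**Weyl's inequality.** *If $\beta_0,\dots,\beta_d\in\mathbb R$ and $|\mathbb E_{y\in[M]}e(\sum_j\beta_jy^j)|\ge\delta$, then there is a positive integer $p\le\delta^{-O(1)}$ with $\|p\beta_j\|_{\mathbb T}\le\delta^{-O(1)}/M^j$ for $1\le j\le d$.*

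A *system* is a finite nonempty set $X$ with an action of $\mathbb Z$, written $x+n$. We give $X$ the uniform probability measure. A function $w$ on $X$ is *invariant* if $w(x+1)=w(x)$ for all $x$. The systems we need are $\mathbb Z/N\mathbb Z$ and disjoint unions of cycles. The unions let us carry extra parameters through an induction.

For $f:X\to\mathbb C$ and $s\geq1$, define
$$\|f\|_{s,q,L}=\max\Big|\mathbb E_{x\in X}\,\mathbb E_{n\in[L]^s}\,f\big(x+q(n_1+\dots+n_s)\big)\prod_{j=1}^sb_j(x,n)\Big|,$$
where the maximum is over 1-bounded functions $b_j$ such that $b_j$ does not depend on $n_j$. In particular,
$$\|f\|_{1,q,L}=\mathbb E_x\big|\mathbb E_{n\in[L]}f(x+qn)\big|.$$
These quantities are unchanged by conjugating $f$. They are nondecreasing in $s$: replace $x$ by $x+qn_{s+1}$ and take $b_{s+1}=1$.

Given $q$, put $\Delta_{u,v}f(x)=f(x+qu)\overline{f(x+qv)}$. For $h=(u_1,v_1,\dots,u_{s-1},v_{s-1})$, put
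$$\Delta_h=\Delta_{u_1,v_1}\cdots\Delta_{u_{s-1},v_{s-1}}.$$
This is the identity when $s=1$.

**Lemma 2.** *Let $s\ge1$, and let $h$ range over $[H]^{2(s-1)}$.*

*(a) Let $\mathbb E_yF_y$ be a finite convex combination of 1-bounded functions on $X$. Then*
$$\|\mathbb E_yF_y\|_{s+1,q,H}^{2^{s-1}}\le2\,\mathbb E_{x,h}\max_{\xi\in\mathbb R}\big|\mathbb E_{n\in[2H]}\,\mathbb E_y\,\Delta_hF_y(x+qn)\,e(\xi n)\big|.$$

*(b) If $f$ is 1-bounded, then*
$$\mathbb E_h\|\Delta_hf\|_{1,qq',L}\le\|f\|_{s,qq',L}+2sq'L/H.$$

*Proof.* (a) In the average defining $\|\mathbb E_yF_y\|_{t+1,q,H}$, apply Cauchy–Schwarz in the variables $x,y,n_1,\dots,n_t$. This removes $b_{t+1}$ and replaces $n_{t+1}$ by two copies $u,v$. For $j\le t$, the two resulting copies of $b_j$ still do not depend on $n_j$. Hence
$$\|\mathbb E_yF_y\|_{t+1,q,H}^2\le\mathbb E_{u,v\in[H]}\|\mathbb E_y\Delta_{u,v}F_y\|_{t,q,H}.$$
Using this $s-1$ times, together with Cauchy–Schwarz, bounds the left side of (a) by $\mathbb E_h\|\mathbb E_y\Delta_hF_y\|_{2,q,H}$.

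For any $\phi:[2H]\to\mathbb C$ and 1-bounded $b_1,b_2$, Fourier inversion, Cauchy–Schwarz and Parseval give
$$\Big|\sum_{n_1,n_2\in[H]}\phi(n_1+n_2)b_1(n_2)b_2(n_1)\Big|\le H\max_\xi\Big|\sum_{n\in[2H]}\phi(n)e(\xi n)\Big|.$$
Apply this for each $x,h$ with $\phi(n)=\mathbb E_y\Delta_hF_y(x+qn)$.

(b) Put $Q=qq'$. By iteration, it suffices to prove
$$\mathbb E_{u,v\in[H]}\|\Delta_{u,v}f\|_{t,Q,L}\le\|f\|_{t+1,Q,L}+2q'L/H.$$
For all integers $u,v$, choose functions $b_j^{u,v}$ attaining the norm on the left, with phases that make the absolute value unnecessary. Replace $u$ by $u+q'n_{t+1}$ and average over $n_{t+1}\in[L]$. By the shift rule this costs at most $2q'L/H$. For fixed $u,v$, what remains is the average over $x$ and $n\in[L]^{t+1}$ of
$$f\big(x+qu+Q(n_1+\dots+n_{t+1})\big)\,\overline{f\big(x+qv+Q(n_1+\dots+n_t)\big)}\,\prod_{j=1}^tb_j^{u+q'n_{t+1},v}(x,n_1,\dots,n_t).$$
The conjugated factor does not depend on $n_{t+1}$. Translating $x$ by $-qu$ shows that this average has modulus at most $\|f\|_{t+1,Q,L}$. ∎

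## 3. A crude PET argument

**Lemma 3.** *For each $k\ge1$ there are $s$ and $C$, depending only on $d$ and $k$, with the following property. Let $P_0,\dots,P_k$ have height at most $B$, with $P_0-P_i$ nonconstant for all $i\geq1$. Let $f_0,\dots,f_k$ and $w_y$ $(y\in\mathbb Z)$ be 1-bounded functions on a system, with each $w_y$ invariant. If $M\ge B^CL$ and*
$$\Big|\mathbb E_x\,\mathbb E_{y\in[M]}\,w_y(x)\prod_{i=0}^kf_i(x+P_i(y))\Big|\ge\delta,\tag{3}$$
*then $\|f_0\|_{s,q,L}\ge\delta^C$ for some $q\le B^C$.*

*Proof.* Subtracting one integer polynomial from all the $P_i$ does not change (3), since we can translate $x$. Call the family *normal* if $P_0$ has maximal degree in it. Subtracting a member $P^*$ that maximizes $\deg(P_0-P^*)$ makes any family normal, because
$$P_i-P^*=(P_0-P^*)-(P_0-P_i).$$
So assume that the family is normal.

The *type* of a family is $(t_d,\dots,t_1)$, where $t_j$ is the number of distinct leading coefficients among its members of degree $j$. We order types lexicographically.

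*Reducing the type.* Suppose that $\deg P_0\ge2$. Put
$$v_y(x)=w_y(x)\prod_{i:\ P_i\text{ nonconstant}}f_i(x+P_i(y)),\qquad J=\lceil4(k+1)\delta^{-2}\rceil.$$
By Cauchy–Schwarz and the shift rule,
$$\delta^2\le\|\mathbb E_yv_y\|_2^2\le\mathbb E_y\|\mathbb E_{j\in[J]}v_{y+j}\|_2^2+O(J/M)=\mathbb E_{j,j'\in[J]}\mathbb E_y\langle v_y,v_{y+j'-j}\rangle+O(J/M).$$

Since $\deg P_0\geq2$, for each $0\le i\le k$ there is at most one integer $h$ for which $P_0(y)-P_i(y+h)$ is constant. These values of $h=j'-j$ contribute at most $(k+1)/J\le\delta^2/4$, and the error term is at most $\delta^2/4$. Hence some other $h$, with $|h|<J$, satisfies
$$|\mathbb E_y\langle v_y,v_{y+h}\rangle|\ge\delta^2/2.$$

This is an inequality of the form (3). Its family consists of $P_i(y)$ and $P_i(y+h)$ for the nonconstant $P_i$, so it has the same type as before. The function attached to $P_0(y)$ is still $f_0$, and $P_0(y)$ differs from every other member by a nonconstant polynomial.

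Now subtract a member $P^*$ from the new family. If the degrees are not all equal, choose $P^*$ of least degree. Otherwise choose it to maximize $\deg(P_0-P^*)$. In both cases the resulting family is normal. The entry of the type at degree $\deg P^*$ drops by one and the entries at higher degrees do not change, so the type decreases.

*Termination.* Each step lowers the type and at most doubles the size of the family. Types are well ordered, and families of bounded size have only finitely many types. Induction on the type therefore bounds the number of steps in terms of the initial type and size, and hence in terms of $d$ and $k$.

Throughout the process, the heights are thus $B^{O(1)}$ and the lower bounds are $\delta^{O(1)}$. In particular, all the errors $O(J/M)$ are acceptable if $C$ is large.

*The linear case.* We end with an inequality (3) for $k'+1=O(1)$ polynomials of degree at most one, with lower bound $\delta^{O(1)}$. After subtracting $P_0$, we have $P_0=0$ and $P_i(y)=a_iy+c_i$ with $0<|a_i|\le B^{O(1)}$ for $i\ge1$. Put $q=\prod_i|a_i|$. Substitute
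$$x\mapsto x+q(n_0+\dots+n_{k'}),\qquad y\mapsto y-\sum_{i=1}^{k'}\frac q{a_i}n_i,$$
and average over $n_0,\dots,n_{k'}\in[L]$. The shift rule gives an error $O(qL/M)$.

The weight is independent of $n_0$, since it is invariant. For $i\ge1$, the factor containing $f_i$ is independent of $n_i$. So for each fixed $y$, the average has modulus at most $\|f_0\|_{k'+1,q,L}$. This norm is therefore at least $\delta^{O(1)}$, and monotonicity in $s$ completes the proof. ∎

## 4. An inverse theorem using many scales

A *ladder above $L$* is a nonempty set of integers $\mathcal M=\{M_1<\dots<M_K\}$ such that
$$M_1\ge L^{d+1},\qquad M_{j+1}\ge M_j^{d+1}\quad(1\le j<K).$$
We write $\mathbb E_{y\sim\mathcal M}$ for $\mathbb E_{M\in\mathcal M}\mathbb E_{y\in[M]}$.

Let $P_0,\dots,P_m$ and $R_1,\dots,R_\ell$, with $\ell\ge0$, have height at most $B$. Suppose that
$$1,\ P_1-P_0,\ \dots,\ P_m-P_0,\ R_1,\ \dots,\ R_\ell\quad\text{are linearly independent.}\tag{4}$$
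In particular $m+\ell\le d$. Let $\gamma_1,\dots,\gamma_\ell$ be real invariant functions on a system $X$, and define the *twist*
$$\theta_x(y)=\sum_j\gamma_j(x)R_j(y).$$
For 1-bounded functions $f_0,\dots,f_m$ on $X$, put
$$\Lambda_{\mathcal M}(f_0,\dots,f_m)=\mathbb E_x\,\mathbb E_{y\sim\mathcal M}\,e(\theta_x(y))\prod_{i=0}^mf_i(x+P_i(y)).$$
The twist is needed only for the induction.

**Proposition 4.** *For all $m,s\ge1$ there is $C=C(d,m,s)$ such that the following holds for all data as above. Let $L\ge B^C$, and let $\mathcal M$ be a ladder above $L$ with $|\mathcal M|\ge\delta^{-C}$. If*
$$|\Lambda_{\mathcal M}(f_0,\dots,f_m)|\ge\delta,$$
*then for each $i$ there is $q\le B^C$ with $\|f_i\|_{s,q,L}\ge\delta^C$.*

*Proof.* Call this statement $I(m,s)$. The hypotheses are symmetric in the pairs $(P_i,f_i)$, so it suffices to treat $i=0$. Subtracting $P_m$ from every $P_i$ at most doubles the heights, so we may assume that $P_m=0$. Then (4) says that
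$$1,\ P_0,\ \dots,\ P_{m-1},\ R_1,\ \dots,\ R_\ell\quad\text{are linearly independent.}\tag{5}$$

We always choose $C$ last. Exponents written $O(1)$ may depend on the constants in cases already proved, but not on $C$. Thus an error $B^{O(1)}/L$ is negligible compared with a lower bound $\delta^{O(1)}$.

Some $M\in\mathcal M$ satisfies $|\Lambda_{\{M\}}(f_0,\dots,f_m)|\ge\delta$, and $M\ge L^2\ge B^CL$. So Lemma 3 proves $I(m,s)$ for all $s$ that are sufficiently large in terms of $d$ and $m$. By induction on $m$, downward induction on $s$ and monotonicity of the norms, it remains to prove $I(1,1)$ and the implication
$$I(m,s+1)\ \text{ and }\ I(m-1,1)\quad\Longrightarrow\quad I(m,s)\qquad(m\ge2,\ s\geq1).\tag{6}$$

### Proof of $I(1,1)$

Each orbit of $X$ is a cycle. So $L^2(X)$ has an orthonormal basis of functions $\chi$, each supported on one orbit, with $\chi(x+n)=e(\xi_\chi n)\chi(x)$. Let $\theta_\chi$ be the twist on that orbit. Write $f_0=\sum c_\chi\chi$, so that $\sum|c_\chi|^2\le1$. With $M$ as above, Cauchy–Schwarz and Parseval give
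$$\delta^2\le\mathbb E_x\big|\mathbb E_{y\in[M]}e(\theta_x(y))f_0(x+P_0(y))\big|^2=\sum_\chi|c_\chi|^2\,\big|\mathbb E_{y\in[M]}e\big(\theta_\chi(y)+\xi_\chi P_0(y)\big)\big|^2.$$

The $\chi$ for which the last average has modulus at least $\delta/2$ therefore carry mass $\sum|c_\chi|^2\ge\delta^2/2$. Apply Weyl's inequality to each of them, and pigeonhole the denominator. We obtain a positive integer $p\le\delta^{-O(1)}$ and a set $S$ of basis functions with $\sum_{\chi\in S}|c_\chi|^2\ge\delta^{O(1)}$. For each $\chi\in S$, every nonconstant coefficient of $p(\theta_\chi+\xi_\chi P_0)$ is within $\delta^{-O(1)}/M$ of an integer.

By (5) and Cramer's rule, there is a linear form $\lambda$ in the coefficients of a polynomial, with integer multipliers of size $B^{O(1)}$, such that
$$\lambda(1)=\lambda(R_1)=\dots=\lambda(R_\ell)=0,\qquad\lambda(P_0)\ge1.$$
Put $q=p\lambda(P_0)\le B^{O(1)}$. Applying $\lambda$ to $p(\theta_\chi+\xi_\chi P_0)$ gives
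$$\|q\xi_\chi\|_{\mathbb T}\le B^{O(1)}/M\le1/(20L)\qquad(\chi\in S).$$
Hence $|\mathbb E_{n\in[L]}e(q\xi_\chi n)|\ge1/2$ for $\chi\in S$. Since $f_0$ is 1-bounded,
$$\|f_0\|_{1,q,L}\ge\mathbb E_x\big|\mathbb E_{n\in[L]}f_0(x+qn)\big|^2\ge\frac14\sum_{\chi\in S}|c_\chi|^2\ge\delta^{O(1)}.$$

### Proof of (6)

**Step 1: two dual functions correlate.** Put $K=|\mathcal M|$ and $t=\lceil8\delta^{-2}\rceil$. Divide the smallest $t\lfloor K/t\rfloor$ elements of $\mathcal M$ into $t$ consecutive runs of equal length, numbered in increasing order. Let $H_a$ be the least element of the $a$th run, and let $\mathcal M_a$ be the rest of that run.

Each $\mathcal M_a$ is a ladder above $H_a$. It has at least $K/t-2$ elements, which is enough for both inductive hypotheses when $C$ is large. Define
$$F_y(x)=e(\theta_x(y))\prod_{i<m}f_i(x+P_i(y)),\qquad G_a=\mathbb E_{y\sim\mathcal M_a}F_y.$$

Fewer than $2t\le\delta K/2$ elements of $\mathcal M$ lie in no $\mathcal M_a$. Hence $|\mathbb E_x\,f_m(x)\,\mathbb E_{a\in[t]}G_a(x)|\ge\delta/2$, and so
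$$\frac{\delta^2}4\le\|\mathbb E_{a\in[t]}G_a\|_2^2\le\frac1t+\max_{a<b}|\langle G_b,G_a\rangle|.$$
We can therefore fix $a<b$ with
$$\big|\Lambda_{\mathcal M_b}(f_0,\dots,f_{m-1},\overline{G_a})\big|=|\langle G_b,G_a\rangle|\ge\delta^2/8.$$

Put $H=H_b$. Apply $I(m,s+1)$ to the last function in this count, with $H$ in place of $L$. We obtain $q\le B^{O(1)}$ such that
$$\|G_a\|_{s+1,q,H}\ge\delta^{O(1)}.\tag{7}$$
The scale $H$ is much larger than the shifts that occur in $G_a$. Indeed, since $a<b$,
$$M^d\le H/M\le H/L\qquad\text{for all }M\in\mathcal M_a.\tag{8}$$

**Step 2: a shorter progression.** Let $h$ range over $[H]^{2(s-1)}$. By (7) and Lemma 2(a), there are real numbers $\xi=\xi(x,h)$ and $\beta=\beta(x,h)$ such that
$$\mathbb E_{x,h}\,\mathbb E_{n\in[2H]}\,\mathbb E_{y\sim\mathcal M_a}\,e\big(\beta+\xi n+\varepsilon\theta_x(y)\big)\prod_{i<m}\Delta_hf_i\big(x+qn+P_i(y)\big)\ge\delta^{O(1)}.\tag{9}$$
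Here $\varepsilon=1$ if $s=1$. If $s>1$ then $\varepsilon=0$, because differencing cancels the invariant twist. We will recognize (9) as a twisted count with only $m$ functions.

Write $y=qz-r$ with $0\le r<q$ and $1\le z\le\lfloor M/q\rfloor$. This omits fewer than $q$ values of $y\in[M]$, at a cost of $O(q/L)$. By the pigeonhole principle we can fix $r$ so that the average in (9) still has modulus at least $\delta^{O(1)}$, where now $y=qz-r$ and
$$z\sim\widetilde{\mathcal M}=\{\lfloor M/q\rfloor:M\in\mathcal M_a\}.$$

The set $\widetilde{\mathcal M}$ is a ladder above $L$, of the same size as $\mathcal M_a$. Indeed, $q\le L\le H_a$ and $M\ge H_a^2$ give $\lfloor M/q\rfloor\ge H_a\ge L^{d+1}$. The spacing is preserved because $\lfloor M^{d+1}/q\rfloor\ge\lfloor M/q\rfloor^{d+1}$.

Define integer polynomials of height $B^{O(1)}$ by
$$\widetilde P_i(z)=\frac{P_i(qz-r)-P_i(-r)}q\quad(i<m),\qquad\widetilde R_j(z)=R_j(qz-r)\quad(j\le\ell),\qquad\widetilde R_{\ell+1}=\widetilde P_1.$$
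The last definition uses $m\ge2$. By (5), the list $1,\widetilde P_0,\dots,\widetilde P_{m-1},\widetilde R_1,\dots,\widetilde R_\ell$ is linearly independent. The list
$$1,\ \widetilde P_1-\widetilde P_0,\ \dots,\ \widetilde P_{m-1}-\widetilde P_0,\ \widetilde R_1,\ \dots,\ \widetilde R_{\ell+1}$$
has the same length and the same span. So the new polynomials satisfy (4) with $m-1$ in place of $m$.

Consider the system
$$\widetilde X=X\times[H]^{2(s-1)}\times\mathbb Z/2H\mathbb Z,$$
on which $\mathbb Z$ acts in the last coordinate only. Represent that coordinate by $n\in[2H]$. For $i<m$, put
$$g_i(x,h,n)=\Delta_hf_i\big(x+P_i(-r)+qn\big)\cdot\begin{cases}e(\beta+\xi n)&\text{if }i=1,\\1&\text{if }i\ne1.\end{cases}$$
Also put
$$\widetilde\theta_{(x,h,n)}(z)=\varepsilon\theta_x(qz-r)-\xi\widetilde P_1(z).$$
This is a combination of $\widetilde R_1,\dots,\widetilde R_{\ell+1}$ whose coefficients do not depend on $n$, so it is a twist on $\widetilde X$.

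The integrand of (9) equals
$$e\big(\widetilde\theta_{(x,h,n)}(z)\big)\prod_{i<m}g_i\big(x,h,n+\widetilde P_i(z)\big)$$
whenever all the integers $n+\widetilde P_i(z)$ lie in $[2H]$. By (8), we have $|\widetilde P_i(z)|=O(BH/L)$. So this condition fails for only a proportion $O(B/L)$ of the $n$.

The new data therefore satisfy $|\Lambda_{\widetilde{\mathcal M}}(g_0,\dots,g_{m-1})|\ge\delta^{O(1)}$. By $I(m-1,1)$, there is $q'\le B^{O(1)}$ with
$$\|g_0\|_{1,q',L}\ge\delta^{O(1)}.$$

**Step 3: returning to $f_0$.** For all but at most $q'L$ values of $n\in[2H]$, we have
$$g_0(x,h,n+q'j)=\Delta_hf_0\big(x+P_0(-r)+qn+qq'j\big)\qquad\text{for all }j\in[L].$$
Translating $x$ in $X$, and then using Lemma 2(b), gives
$$\|g_0\|_{1,q',L}=\mathbb E_h\|\Delta_hf_0\|_{1,qq',L}+O(q'L/H)\le\|f_0\|_{s,qq',L}+O(q'L/H).$$
Since $H\ge L^2$, the error is negligible. Thus $\|f_0\|_{s,qq',L}\ge\delta^{O(1)}$ with $qq'\le B^{O(1)}$. This proves (6) and the proposition. ∎

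## 5. Proof of Theorem 1

Let $C=C(d,m,1)$ be as in Proposition 4. That proposition remains true when $C$ increases, so we may take $C$ to be a large integer. Let $\alpha>0$ be the density of the set in Theorem 1, and fix
$$\delta=\frac{\alpha^{m+1}}{2m+2},\qquad K=\lceil\delta^{-C}\rceil,\qquad D=(d+1)^{K+1}.$$
For a family $P=(P_1,\dots,P_m)$, call a set *$P$-free* if it contains no progression (1) with distinct terms.

**Lemma 5.** *Let $P$ be any family as in Theorem 1, of height at most $B$, where $B\geq 1/\delta$. Let $A\subset[N]$ be $P$-free with density $\sigma\ge\alpha$. Suppose that $L=\lfloor N^{1/D}\rfloor\ge B^C$. Then there are a family $P'$ as in Theorem 1, of height at most $B^{Cd}$, and a $P'$-free subset of $[L]$ of density at least $\sigma+\delta^C/4$.*

*Proof.* Identify $[N]$ with $X=\mathbb Z/N\mathbb Z$. Take $P_0=0$, no twist, and the ladder
$$\mathcal M=\{L^{(d+1)^j}:1\le j\le K\}.$$
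Condition (4) holds because $P_1,\dots,P_m$ are linearly independent and vanish at $0$.

For $M\in\mathcal M$ and $y\in[M]$, we have $|P_i(y)|\le dBM^d\le dBN/L$. So only a proportion $O(B/L)$ of the progressions wrap around modulo $N$. Also, only $O(1)$ values of $y$ give an integer progression with a repeated term. As $A$ is $P$-free,
$$\Lambda_{\mathcal M}(1_A,\dots,1_A)=O(B/L),$$
which is at most $\alpha^{m+1}/2$ since $C$ is large.

Put $f=1_A-\sigma$. By telescoping,
$$\Lambda_{\mathcal M}(1_A,\dots,1_A)-\sigma^{m+1}=\sum_{i=0}^m\Lambda_{\mathcal M}(\underbrace{\sigma,\dots,\sigma}_{i},f,1_A,\dots,1_A).$$
One of the summands has modulus at least $\delta$. Proposition 4 gives $q\le B^C$ with
$$\mathbb E_x\big|\mathbb E_{n\in[L]}f(x+qn)\big|\ge\delta^C.$$

The inner average has mean zero in $x$, so its positive part has mean at least $\delta^C/2$. The proportion of $x\in[N]$ with $x+qL>N$ is at most $qL/N\le L^{2-D}\le\delta^C/4$. Hence there is an $x$ with $x+q[L]\subset[N]$ for which
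$$A'=\{n\in[L]:x+qn\in A\}$$
has density at least $\sigma+\delta^C/4$.

The set $A'$ is $P'$-free for $P_i'(y)=P_i(qy)/q$. These polynomials are linearly independent, have zero constant terms, and have height at most $Bq^{d-1}\le B^{Cd}$. ∎

Let $B_0$ be the least integer that is at least $1/\delta$ and bounds the heights of the original polynomials. Put
$$B_j=B_0^{(Cd)^j},\qquad N_j=\lfloor N^{1/D^j}\rfloor,\qquad T=\lceil4\delta^{-C}\rceil.$$
Note that $N_{j+1}=\lfloor N_j^{1/D}\rfloor$.

If $N_T\ge B_T$, then $N_{j+1}\ge B_j^C$ for every $j<T$. We could then apply Lemma 5 $T$ times and obtain a set of density greater than $1$. Therefore $N_T<B_T$, which gives $N<B_0^{(CdD)^T}$. Taking logarithms twice,
$$\log\log N\le\log\log B_0+T\log(CdD)\ll_{P_1,\dots,P_m}\delta^{-2C}\ll\alpha^{-2C(m+1)}.$$
Since $m\le d$, this proves Theorem 1 with $c$ depending only on $d$. ∎
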